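\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\Id}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\numberwithin{equation}{section}

\begin{document}

\title[Singularities of minimizers in homotopy classes]{Fueter maps and codimension two singularities of minimizers in homotopy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak limit of a minimizing sequence for the Dirichlet energy in a homotopy class of maps from an $n$-manifold is known to be smooth outside a closed set of finite $(n-2)$-dimensional measure. We prove that this is optimal for every $n\geq 3$. Given a closed nowhere dense subset $K$ of the circle, we construct a smooth closed target and a homotopy class of maps from the flat $n$-torus in which every minimizing sequence converges weakly, up to translations, to one harmonic map with singular set $\{0\}\times K\times\T^{n-3}$. The convergence is strong exactly when $K$ has measure zero. A corresponding result holds for the relaxed energy on the Euclidean three-ball.
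\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ and $(N,h)$ be smooth closed Riemannian manifolds with $\dim M=n$, and regard $N$ as a submanifold of a Euclidean space. The Dirichlet energy of $u\in W^{1,2}(M,N)$ is
\[E(u)=\int_M e(u)\,dv,\qquad e(u)=\tfrac12|\nabla u|^2 .\]
The map $u$ is weakly harmonic if it solves the Euler--Lagrange equation of $E$ in the sense of distributions. We write $\sing u$ for the complement of the largest open set on which $u$ has a smooth representative.

Eells and Sampson \cite{ES} asked whether the homotopy class $[u_0]\subset C^\infty(M,N)$ of a given map contains a harmonic map. The direct approach is to minimize $E$ in $[u_0]$. When $n=2$, the weak limit of a minimizing sequence is smooth, and compactness fails only through bubbling at finitely many points (see Sacks and Uhlenbeck \cite{SaU}).

When $n\geq3$, Schoen and Uhlenbeck \cite{SU} proved that a map minimizing $E$ among all $W^{1,2}$ maps has a singular set of dimension at most $n-3$, which is discrete if $n=3$. Their theory does not cover minimizing sequences in a homotopy class, since its comparison maps need not be approximable in the class. White \cite{W1,W2} determined how much of the homotopy class survives in the limit and raised the question of regularity. For the $p$-energy, Lin \cite{L} proved that the weak limit is weakly $p$-harmonic and regular outside a closed set of finite $\cH^{n-p}$-measure. Hong \cite[Theorem 1.5]{H} obtained this for homogeneous targets by a flow method. For $p=2$ the estimate reads
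\begin{equation}\label{known}
\cH^{n-2}(\sing u)<\infty .
\end{equation}
This is a full dimension weaker than the Schoen--Uhlenbeck estimate. Energy can certainly concentrate on an $(n-2)$-dimensional set, but the question remained whether the limit map itself is regular outside a set of codimension three.

We answer this question in the negative, and show that \eqref{known} cannot be improved. The examples come from a first order system. Let $X=T^*\mathbb{CP}^1$ carry the Eguchi--Hanson hyperk\"ahler metric \cite{EH,C}, with complex structures $I_1,I_2,I_3$, and let $V_1,V_2,V_3$ be vector fields generating the action of $SO(3)$ on $X$. Put $\T=\R/2\pi\mathbb Z$ and give $\T^n$ the flat metric. For a triple $A=(A^1,A^2,A^3)$ of one-forms on $\T^3$, the Fueter equation for $v:\T^3\to X$ is
\begin{equation}\label{Fueter}
\sum_{i=1}^3 I_i\Big(\partial_i v+\sum_{\alpha=1}^3A^\alpha_i\,V_\alpha(v)\Big)=0 .
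\end{equation}
Our first result prescribes the singular set of a limit of solutions.

\begin{thm}\label{T1}
Let $K\subset\T$ be nonempty, closed and nowhere dense, and let $\Sigma=\{0\}\times K\subset\T^2\times\T$. There are smooth forms $A_j\to A$ in $C^\infty(\T^3)$, and mutually homotopic smooth solutions $v_j$ of \eqref{Fueter} with $A_j$ in place of $A$, taking values in a fixed compact set, such that:
\begin{enumerate}
\item[(i)] $v_j$ converges to a map $v$ weakly in $W^{1,2}(\T^3)$ and in $C^\infty_{loc}(\T^3\setminus\Sigma)$;
\item[(ii)] $\sing v=\Sigma$, and $\nabla v\notin L^r$ near any point of $\Sigma$, for any $r>2$;
\item[(iii)] $\lim_{j\to\infty} E(v_j)=E(v)+a_0\cH^1(K)$, where $a_0$ is the area of the zero section of $X$.
\end{enumerate}
\end{thm}

For the compactness theory of such equations, see Walpuski \cite{Wa} and Bellettini and Tian \cite{BT}. Our main result is the following application to homotopy classes.

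\begin{thm}\label{T2}
There is a smooth metric $h_0$ on $N=S^2\times S^2\times\T^3$ with the following property. Let $n\geq3$ and let $K\subset\T$ be nonempty, closed and nowhere dense. Then there are a smooth metric $h$ on $N$, as close to $h_0$ in $C^\infty$ as we wish, a smooth map $u_0:\T^n\to N$ and a weakly harmonic map $u:\T^n\to(N,h)$ such that:
\begin{enumerate}
\item[(i)] $\sing u=\{0\}\times K\times\T^{n-3}$, and $\nabla u\notin L^r$ near any singular point, for any $r>2$;
\item[(ii)] for every minimizing sequence $\{w_k\}$ of $E$ in $[u_0]$ there are $c_k\in\T^n$ such that $w_k(\cdot+c_k)\to u$ weakly in $W^{1,2}$;
\item[(iii)] $\inf_{[u_0]}E=E(u)+a_0\,\cH^{n-2}(\sing u)$.
\end{enumerate}
\end{thm}

If $K$ is a Cantor set of positive length, then every weak limit of every minimizing sequence in $[u_0]$ has a singular set of positive $\cH^{n-2}$-measure. So no flow or other regularization of the sequence can produce a better limit. The codimension three estimate fails even when no energy is lost.

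\begin{cor}\label{Cor}
If $\cH^1(K)=0$, the convergence in Theorem \ref{T2}(ii) is strong, and $u$ minimizes $E$ in the strong $W^{1,2}$-closure of $[u_0]$. In particular $u$ is a stable stationary harmonic map. Every number in $[n-3,n-2]$ is the Hausdorff dimension of the singular set of such a minimizer.
\end{cor}

Stationary harmonic maps satisfy $\cH^{n-2}(\sing u)=0$, by Evans \cite{E} and Bethuel \cite{B}. The closest earlier result is due to Jiang, Li and Yu \cite{JLY}, who recently constructed stationary harmonic maps with singular sets of dimension $n-2$, disproving the codimension three conjecture for stationary maps. What is new here is that the maps are global minimizers in a homotopy class, unique up to translations, and that in Theorem \ref{T2} the singular set may have positive measure.

The same phenomenon occurs for the Dirichlet problem on the unit ball $B^3\subset\R^3$.

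\begin{thm}\label{T3}
Let $K\subset(-1,1)$ be nonempty, compact and nowhere dense. There are a smooth metric $h$ on $N$ and a smooth map $\varphi:\partial B^3\to N$, admitting smooth extensions to $\overline{B^3}$, such that all minimizing sequences of $E$ among these extensions converge weakly to the same map $u$, and $\sing u=\{0\}\times K$.
\end{thm}

Thus $u$ is the unique minimizer of the relaxed energy. For the target $S^2$, this energy was introduced by Bethuel, Brezis and Coron \cite{BBC}, and \eqref{known} was proved by Giaquinta, Modica and Sou\v cek \cite{GMS}. In the axially symmetric setting the singularities are isolated, by Hardt, Lin and Poon \cite{HLP} (see also \cite{DWW}).

\begin{rem}
The freedom to choose a smooth, non-analytic metric $h$ is essential to our method. We do not decide whether \eqref{known} is optimal for analytic or homogeneous targets, and we do not treat $p\geq3$.
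\end{rem}

To prove Theorem \ref{T1} we place a holomorphic sphere of size $\lambda(x_3)$ along the $x_3$-axis, with $\lambda$ vanishing to infinite order on $K$. We then correct this map until its error is smooth across $\Sigma$ and can be absorbed in $A$. Shrinking a smooth profile in this way and adjusting the ambient data is an idea of Simon \cite{S}, whose minimal hypersurfaces were shown to be area-minimizing by Liu \cite{Li}. Our minimality proof starts from the known energy identity for Fueter maps (see \cite{CL,HNS,Wa}). For $A\neq0$ that identity contains a curvature term which is not a homotopy invariant. The key step is to pass to the graph of $v$ and to compensate this term by a change of the target metric.

In Section 2 we prove Theorem \ref{T1}. In Section 3 we construct $h$ and establish an energy identity for it. Theorem \ref{T2} and Corollary \ref{Cor} are proved in Section 4, and Theorem \ref{T3} in Section 5.

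\section{Weighted estimates and existence of singular solutions}

We use the following standard facts about $X$ \cite{EH,C}. The complex structures $I_1,I_2,I_3$ are orthogonal, parallel and anticommuting. We label them so that $I_3$ is the usual complex structure of $T^*\mathbb{CP}^1$ and
\begin{equation}\label{quat}
I_2I_1=I_3,\qquad I_3I_2=I_1,\qquad I_1I_3=I_2 .
\end{equation}
The group $SO(3)$ acts by the cotangent lifts of rotations, and preserves the metric and each $I_a$. Multiplication of tangent vectors by complex numbers always refers to $I_3$.

Let $\rho:X\to[0,\infty)$ be the squared length of a covector in the round metric, and let $S_0=\{\rho=0\}$. At $q\in S_0$ the vectors $V_\alpha(q)$ span $T_qS_0$, while $I_3T_qS_0=T_qS_0$ and $I_1T_qS_0=(T_qS_0)^\perp$. Hence the linear map
\begin{equation}\label{onto}
\R^9\ni(A_i^\alpha)\longmapsto\sum_{i,\alpha}A_i^\alpha I_iV_\alpha(q)\in T_qX
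\end{equation}
is onto, and it has a right inverse $\mathcal R(q)$ depending smoothly on $q$ near $S_0$.

Let $\iota:\C\cup\{\infty\}\to S_0$ be the standard holomorphic parametrization. Embed $X$ isometrically in $\R^L$ with $\iota(\infty)=0$, and let $\pi$ be the nearest point projection onto $X$. Fix $d_0>0$ so small that $\pi$ is smooth on the closed $d_0$-neighborhood of $S_0$ and maps it into the part of $\{\rho<1\}$ where $\mathcal R$ is defined. Fix also a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$.

Write $\zeta=x_1+ix_2$, $z=x_3$ and $D=\{|\zeta|\leq1\}\subset\T^2$. Choose a smooth $f:\T\to[0,1]$ with zero set $K$. For parameters $\delta,\varepsilon\in(0,1]$ put
\[\lambda(z)=\delta\exp\Big(-\frac1{f(z)+\varepsilon}\Big),\qquad s=(|\zeta|^2+\lambda^2)^{1/2},\qquad\eta=\frac\zeta\lambda .\]
Then $s=\lambda\br\eta$, where $\br\eta=(1+|\eta|^2)^{1/2}$. \emph{All constants in this section are independent of $\delta$ and $\varepsilon$.} For $l\geq1$ and every $\kappa>0$,
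\begin{equation}\label{log}
|\partial_z^l\log\lambda|\leq C_l(f+\varepsilon)^{-l-1}\leq C_{l,\kappa}\lambda^{-\kappa}.
\end{equation}

Let $F$ be a family of smooth functions on $D\times\T$, indexed by $(\delta,\varepsilon)$. We write $F\in\cO(\lambda^\sigma s^\nu)$ if
\[|\partial_\zeta^\beta\partial_z^lF|\leq C_{\beta,l,\kappa}\,\lambda^{\sigma-\kappa}s^{\nu-|\beta|}\quad\text{for all }\beta,\ l\text{ and all }\kappa>0 .\]
Here $\partial_\zeta^\beta$ is any real derivative in $(x_1,x_2)$. The $m$-th seminorm of $F$ is the best constant for $|\beta|+l\leq m$ and $\kappa=1/m$. These seminorms increase with $m$. We set
\[\cN=\bigcap_{\nu}\cO(\lambda s^\nu).\]
The following rules are consequences of the product and chain rules.
\begin{enumerate}
\item[(a)] Exponents add under products. The derivative $\partial_z$ preserves each class, and $\partial_\zeta$ lowers $\nu$ by one. Since $\lambda\leq s\leq\sqrt2$, we have $\cO(\lambda^{\sigma+1}s^{\nu-1})\subset\cO(\lambda^\sigma s^\nu)\subset\cO(\lambda^\sigma s^{\nu-1})$.
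\item[(b)] Let $Y,Y'\in\cO(1)$ with $Y-Y'\in\cO(\lambda^\sigma s^\nu)$. If $\Psi$ is smooth near a fixed compact set containing the segments $[Y,Y']$, then $\Psi(Y)\in\cO(1)$ and $\Psi(Y)-\Psi(Y')\in\cO(\lambda^\sigma s^\nu)$.
\item[(c)] The class $\cN$ is closed under differentiation and under multiplication by $\cO(1)$. It contains every element of $\cO(\lambda s^\nu)$ that vanishes on $\{s\leq r\}$ for a fixed $r>0$. Each $F\in\cN$ satisfies $\|F\|_{C^m}\leq C_m\delta^{1/2}$ for all $m$.
\item[(d)] $F\in\cO(\lambda^\sigma s^\nu)$ if and only if $\hat F(\eta,z)=F(\lambda\eta,z)$ satisfies
\[|\partial_\eta^\beta\partial_z^l\hat F|\leq C_{\beta,l,\kappa}\lambda^{\sigma+\nu-\kappa}\br\eta^{\nu-|\beta|}\quad\text{for }|\eta|\leq1/\lambda .\]
\end{enumerate}
For (d), use \eqref{log} and note that the $z$-derivatives at fixed $\eta$ and at fixed $\zeta$ differ by $(\log\lambda)'\,\zeta\cdot\nabla_\zeta=(\log\lambda)'\,\eta\cdot\nabla_\eta$.

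Let $\cS^\nu$ be the space of smooth functions $g$ on $\C$ with $|\partial^\beta g|\leq C_\beta\br\eta^{\nu-|\beta|}$ for all $\beta$. We begin with a version of the Cauchy transform.

\begin{lem}\label{Cauchy}
For each integer $l\geq-2$ there is a linear operator $T_l$ with $\partial_{\bar\eta}T_lg=g$ which is continuous from $\cS^\nu$ to $\cS^{\nu+1}$ for all $\nu\in(l,l+1)$. The same holds for $l=-3$ on the subspace of odd functions.
\end{lem}
\begin{proof}
For $l\geq-2$ put
\[T_lg(\eta)=\frac1\pi\int_\C\Big(\frac1{\eta-y}+1_{\{|y|\geq1\}}\sum_{j=0}^{l+1}\frac{\eta^j}{y^{j+1}}\Big)g(y)\,dy ,\]
where $dy$ is Lebesgue measure and the sum is empty if $l=-2$. On $\{|y|\geq2\br\eta\}$ the kernel is bounded by $2\br\eta^{l+2}|y|^{-l-3}$. Since $\nu<l+1$, this region contributes at most $C\br\eta^{\nu+1}$. On $\{|y|\leq2\br\eta\}$ each term separately contributes at most $C\br\eta^{\nu+1}$, because $\nu>-2$ and $\nu-j-1>-2$.

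The added terms are holomorphic in $\eta$, so $\partial_{\bar\eta}T_lg=g$. The bounds for the derivatives follow from interior elliptic estimates on discs of radius $\br\eta/2$.

For odd $g\in\cS^\nu$ with $-3<\nu<-2$, put $T_{-3}g=T_{-2}g$. Since $\int g=0$, we have $\eta\,T_{-2}g=T_{-2}(\eta g)\in\cS^{\nu+2}$, which gives the claim.
\end{proof}

Put $\cF(v)=\sum_iI_i\partial_iv$ and $U(\zeta,z)=\iota(\zeta/\lambda)$. Since $\iota$ is a smooth function of $1/\eta$ vanishing at $\eta=\infty$, we have $\iota\in\cS^{-1}$, and so $U\in\cO(\lambda s^{-1})$ by (d). By \eqref{quat},
\begin{equation}\label{CR}
I_1\partial_1v+I_2\partial_2v=I_1(\partial_1v+I_3\partial_2v).
\end{equation}
As $U$ is holomorphic in $\zeta$, it follows that $\cF(U)=I_3\partial_zU\in\cO(\lambda s^{-1})$.

For $\R^L$-valued maps $Y$ with $|Y-U|\leq d_0$, write
\[\Phi(Y)=\cF(\pi(Y))=\sum_{i=1}^3M_i(Y)\partial_iY,\qquad M_i(Y)=I_i(\pi(Y))\,d\pi(Y).\]
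The linearization at $U$ of the first two terms is
\[\cL\phi=\sum_{i=1}^2\big(M_i(U)\partial_i\phi+(dM_i(U)\phi)\,\partial_iU\big).\]
It maps $\cO(\lambda s^\nu)$ to $\cO(\lambda s^{\nu-1})$.

\begin{lem}\label{Taylor}
Let $\xi\in\cO(\lambda)$ and $\phi\in\cO(\lambda s^k)$, with $k\geq0$ and $|\xi|+|\phi|\leq d_0$. Then
\[\Phi(U+\xi+\phi)-\Phi(U+\xi)-\cL\phi\in\cO(\lambda s^k).\]
\end{lem}
\begin{proof}
With $Y_t=U+\xi+t\phi$,
\[\Phi(Y_1)-\Phi(Y_0)=\int_0^1\sum_{i=1}^3\big(M_i(Y_t)\partial_i\phi+(dM_i(Y_t)\phi)\,\partial_iY_t\big)\,dt .\]
The term with $i=3$ lies in $\cO(\lambda s^k)$. We have $Y_t-U\in\cO(\lambda)$ uniformly in $t$. So, by (a) and (b), replacing $Y_t$ by $U$ in the terms with $i=1,2$ causes an error in $\cO(\lambda^2s^{k-1})\subset\cO(\lambda s^k)$.
\end{proof}

\begin{lem}\label{linear}
Suppose that $k=0$ and $F=I_3\partial_zU$, or that $k\geq1$ is an integer and $F\in\cO(\lambda s^{k-1})$ takes values in $T_UX$. Then there is $\phi\in\cO(\lambda s^k)$ with $\cL\phi=-\chi(|\zeta|)F$.
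\end{lem}
\begin{proof}
Use the holomorphic coordinates $(\eta,p)$ for the covector $p\,d\eta$, so that $\iota(\eta)=(\eta,0)$. Let $e_1,e_2$ be the coordinate vector fields along $\iota$. Near $\iota(\infty)$ we have the coordinates $(1/\eta,-\eta^2p)$, whose coordinate fields $e_1',e_2'$ satisfy
\[e_1=-\eta^{-2}e_1',\qquad e_2=-\eta^2e_2'\qquad\text{along }\iota .\]
Therefore, with equivalent seminorms,
\begin{equation}\label{frame}
g_1e_1+g_2e_2\in\cS^\nu\iff g_1\in\cS^{\nu+2}\text{ and }g_2\in\cS^{\nu-2}.
\end{equation}
In holomorphic coordinates \eqref{CR} equals $2I_1\partial_{\bar\zeta}v$, and $\partial_{\bar\zeta}U=0$. Hence, for $\phi=\phi^1e_1+\phi^2e_2$,
\[\cL\phi=2\lambda^{-1}I_1\big((\partial_{\bar\eta}\phi^1)e_1+(\partial_{\bar\eta}\phi^2)e_2\big).\]
Write $\frac12\lambda\chi(|\zeta|)I_1F=g_1e_1+g_2e_2$, extended by zero to all $\eta\in\C$. We must solve $\partial_{\bar\eta}\phi^a=g_a$ for $a=1,2$. By (d) and \eqref{frame}, every seminorm of $\partial_z^lg_1(\cdot,z)$ in $\cS^{k+1}$, and of $\partial_z^lg_2(\cdot,z)$ in $\cS^{k-3}$, is at most $C\lambda^{k+1-\kappa}$.

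If $k=0$, then $g_2$ is odd in $\eta$. Indeed,
\[I_1F=I_2\partial_zU=-(\log\lambda)'\,I_2(\eta e_1)=-(\log\lambda)'\,\bar\eta\,I_2e_1 .\]
The half-turn $(\eta,p)\mapsto(-\eta,-p)$ belongs to $SO(3)$, so it preserves $I_2$. It sends $e_a$ to $-e_a$. Thus the coefficients of $I_2e_1$ in the frame $e_1,e_2$ are even, as required.

In all cases we may therefore put $\phi^1=T_{k+1}g_1$ and $\phi^2=T_{k-3}g_2$. These operators commute with $\partial_z$ at fixed $\eta$. By Lemma \ref{Cauchy} and \eqref{frame}, for every $\kappa\in(0,1)$,
\[|\partial_\eta^\beta\partial_z^l\hat\phi|\leq C\lambda^{k+1-\kappa}\br\eta^{k+\kappa-|\beta|}.\]
On $D\times\T$ we have $\br\eta\leq\sqrt2/\lambda$, so $\phi\in\cO(\lambda s^k)$ by (d).
\end{proof}

\begin{lem}\label{formal}
There is a family of mutually homotopic smooth maps $v=v_{\delta,\varepsilon}:\T^3\to\{\rho<1\}$, equal to $\iota(\infty)$ outside $D\times\T$, such that
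\[v-U\in\cO(\lambda),\qquad\cF(v)\in\cN .\]
\end{lem}
\begin{proof}
\noindent{\bf Step 1.} We construct $\phi_k\in\cO(\lambda s^k)$ for $k\geq0$, supported in $\{s\leq\frac14\}$, with the following properties. First, $|\phi_k|\leq2^{-k-1}d_0$. Second, the $(k+1)$-st seminorm of $\phi_k$ in $\cO(\lambda s^{k-1})$ is at most $2^{-k}$. Third,
\begin{equation}\label{ind}
\Phi(Y_k)\in\cO(\lambda s^{k-1}),\qquad Y_k=U+\phi_0+\dots+\phi_{k-1}.
\end{equation}
We already know \eqref{ind} for $Y_0=U$. Suppose that it holds for some $k$. Let $\Pi(Y)$ be the orthogonal projection onto $T_{\pi(Y)}X$, and put $F=\Pi(U)\Phi(Y_k)$. For $k=0$ this is $I_3\partial_zU$. By (b),
\[\Phi(Y_k)-F=(\Pi(Y_k)-\Pi(U))\Phi(Y_k)\in\cO(\lambda^2s^{k-1})\subset\cO(\lambda s^k).\]
Take $\phi$ from Lemma \ref{linear} and put $\phi_k=\chi(s/r_k)\phi$, with $0<r_k\leq\frac14$.

The functions $\chi(s/r)$ are bounded in $\cO(1)$ uniformly in $r$, because the derivatives of positive order of $\log s=\log\lambda+\log\br\eta$ satisfy the bounds defining $\cO(1)$. So each seminorm of $\phi_k$ in $\cO(\lambda s^{k-1})$ is at most $Cr_k$. Also $|\phi_k|\leq C\lambda^{1/2}\leq Cr_k^{1/2}$ on its support. The first two properties thus hold for a small $r_k$ independent of $\delta$ and $\varepsilon$. By (c) we have $\cL\phi_k+F\in\cN$, and Lemma \ref{Taylor} gives \eqref{ind} for $k+1$.

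\medskip\noindent{\bf Step 2.} Put $\xi=\sum_k\phi_k$. By Step 1, the series converges with all derivatives, $|\xi|\leq d_0$, and $\sum_{k>m}\phi_k\in\cO(\lambda s^m)$ for every $m\geq0$. In particular $\xi\in\cO(\lambda)$. Applying Lemma \ref{Taylor} to this tail, and using \eqref{ind} for $Y_{m+1}$, we get $\Phi(U+\xi)\in\cO(\lambda s^{m-1})$ for every $m$. Hence $\Phi(U+\xi)\in\cN$.

\medskip\noindent{\bf Step 3.} Let $\tilde U=\iota\big(\zeta/(\chi(|\zeta|)\lambda)\big)$, extended by $\iota(\infty)$ to $\T^3$. This map is smooth, since $\iota$ is smooth in $1/\eta$. Put $v=\pi(\tilde U+\xi)$. For $|\zeta|\leq\frac12$ we have $v=\pi(U+\xi)$. For $\frac14\leq|\zeta|\leq1$ we have $v=\tilde U$ and $s\geq\frac14$, and both $U$ and $\tilde U$ satisfy the bounds of $\cO(\lambda)$ there. This proves the two estimates.

Finally, $\pi(\tilde U+t\xi)$ is a homotopy from $\tilde U$ to $v$. The maps $\tilde U$ for different parameters are homotopic, by linear interpolation of the positive functions $\lambda$.
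\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $v_{\delta,\varepsilon}$ as in Lemma \ref{formal}, put
\begin{equation}\label{defA}
A_{\delta,\varepsilon}=-\mathcal R(v_{\delta,\varepsilon})\,\cF(v_{\delta,\varepsilon})\in\cN .
\end{equation}
These forms are smooth on $\T^3$ and vanish outside $D\times\T$. By \eqref{onto}, the pair $(v_{\delta,\varepsilon},A_{\delta,\varepsilon})$ solves \eqref{Fueter}.

Fix $\delta$. By (c), the forms $A_{\delta,\varepsilon}$ are bounded by $C_m\delta^{1/2}$ in each $C^m(\T^3)$. The maps $v_{\delta,\varepsilon}\in\cO(\lambda s^{-1})$ are bounded in each $C^m$ on compact subsets of $\T^3\setminus\Sigma$, because $s$ is bounded below there uniformly in $\varepsilon$. So along some sequence $\varepsilon_j\to0$ we have $A_j\to A$ in $C^\infty(\T^3)$ and $v_j\to v$ in $C^\infty_{loc}(\T^3\setminus\Sigma)$. The functions $\lambda_j$ tend to $\lambda_*=\delta e^{-1/f}$, which vanishes exactly on $K$.

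Lemma \ref{formal} gives, on $D\times\T$,
\begin{equation}\label{close}
|v_j-U_j|\leq C\lambda_j^{1/2},\qquad|\nabla_\zeta(v_j-U_j)|+|\partial_zv_j|\leq C\lambda_j^{1/2}s_j^{-1}.
\end{equation}
Moreover, since $\iota$ is conformal,
\[\int_D\lambda s^{-2}\,d\zeta=\pi\lambda\log(1+\lambda^{-2}),\qquad\frac12\int_D|\nabla_\zeta U|^2\,d\zeta=\operatorname{Area}\iota(\{|\eta|\leq1/\lambda\}).\]
Hence the slice energies $E_j(z)=\frac12\int_{\T^2}|\nabla v_j|^2(\zeta,z)\,d\zeta$ are uniformly bounded, which proves (i).

If $z\notin K$, then $E_j(z)$ tends to the slice energy of $v$. If $z\in K$, then $E_j(z)\to a_0$, while $v(\zeta,z)=\iota(\infty)$ and $\nabla v(\zeta,z)=0$ for $\zeta\neq0$. Dominated convergence gives (iii).

Let $z_0\in K$ and let $J$ be a small interval around $z_0$. Since $K$ is nowhere dense, $J\setminus K$ contains an interval with an endpoint in $K$. For $z\in J\setminus K$, \eqref{close} gives $|\nabla v|\geq c/\lambda_*$ on $\{|\zeta|\leq\lambda_*(z)\}$. As $f\leq C\operatorname{dist}(\cdot,K)$, we obtain for $r>2$
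\[\int_{J\setminus K}\int_{|\zeta|\leq\lambda_*}|\nabla v|^r\,d\zeta\,dz\geq c\int_{J\setminus K}\lambda_*^{2-r}\,dz=\infty .\]
This proves (ii).
\end{proof}

\section{Energy identity and construction of the target}

We keep $v_j,v,A_j,A$ from Section 2, and we will choose $\delta$ small. The K\"ahler forms $\omega_a=\br{I_a\cdot,\cdot}$ of $X$ are closed. By \eqref{quat}, $\br{I_1\xi_1,I_2\xi_2}=-\omega_3(\xi_1,\xi_2)$, and likewise for cyclic permutations. So for $\xi_1,\xi_2,\xi_3\in T_qX$,
\begin{equation}\label{alg}
\frac12\sum_i|\xi_i|^2=\frac12\Big|\sum_iI_i\xi_i\Big|^2+\omega_1(\xi_2,\xi_3)+\omega_2(\xi_3,\xi_1)+\omega_3(\xi_1,\xi_2).
\end{equation}
On $X\times\T^3$, with points $(q,y)$, define the $TX$-valued one-form
\[\theta=dq+\sum_\alpha V_\alpha(q)A^\alpha(y).\]
We write $*dy^1=dy^2\wedge dy^3$, and cyclically. For $3\times3$ matrices, $\Id$ is the identity, $G^+$ and $G^-$ are the symmetric and skew parts of $G$, and $G:Z=\tr(GZ^T)$.

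\begin{lem}\label{div}
For every smooth skew matrix field $W$ on $\T^3$ there is a smooth matrix field $Q$ with
\[Q^-=W,\qquad\sum_b\partial_bQ_{ab}=0,\qquad\|Q\|_{C^m}\leq C_m\|W\|_{C^{m+4}} .\]
\end{lem}
\begin{proof}
Let $W_k$, $k\in\mathbb Z^3$, be the Fourier coefficients of $W$. Put $Q_0=W_0$ and
\[Q_k=W_k-(W_k\hat k)\otimes\hat k-\hat k\otimes(W_k\hat k),\qquad\hat k=k/|k|,\quad k\neq0 .\]
Then $Q_k^-=W_k$, $Q_{-k}=\overline{Q_k}$ and $|Q_k|\leq3|W_k|$. Also $Q_k\hat k=0$, because $\hat k\cdot W_k\hat k=0$. The series $\sum_k Q_ke^{ik\cdot y}$ has the required properties.
\end{proof}

\begin{lem}\label{forms}
There are smooth closed two-forms $\Omega_1,\Omega_2,\Omega_3$ and a smooth matrix field $G$ on $X\times\T^3$ such that
\begin{equation}\label{split}
\omega_a(\theta\cdot,\theta\cdot)=\Omega_a+\sum_bG_{ab}*dy^b .
\end{equation}
Moreover, $G^-(v(y),y)=0$ for $y\notin\Sigma$, and $\|G\|_{C^m}\leq C_m\delta^{1/2}$ on $\{\rho\leq2\}\times\T^3$.
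\end{lem}
\begin{proof}
The fields $V_\alpha$ preserve $\omega_a$ and $X$ is simply connected. So there are functions $\mu_{a\alpha}$ with $d\mu_{a\alpha}=\omega_a(V_\alpha,\cdot)$. Summing over Greek indices, we obtain the usual minimal coupling formula
\begin{align*}
\omega_a(\theta\cdot,\theta\cdot)&=\omega_a+A^\alpha\wedge d\mu_{a\alpha}+\tfrac12\omega_a(V_\alpha,V_\beta)A^\alpha\wedge A^\beta\\
&=\omega_a-d(\mu_{a\alpha}A^\alpha)+\sum_bH_{ab}*dy^b,
\end{align*}
where $H$ is defined by
\[\sum_bH_{ab}*dy^b=\mu_{a\alpha}\,dA^\alpha+\tfrac12\omega_a(V_\alpha,V_\beta)A^\alpha\wedge A^\beta .\]

We claim that $W(y)=H^-(v(y),y)$ extends smoothly across $\Sigma$, although $v$ does not. Define $H_j$ in the same way from $A_j$. By \eqref{defA} and the rules (b) and (c), the functions $H_j^-(v_j(y),y)$ belong to $\cN$. They are therefore bounded by $C_m\delta^{1/2}$ in each $C^m(\T^3)$, and they converge to $W$ off $\Sigma$. This proves the claim, with $\|W\|_{C^m}\leq C_m\delta^{1/2}$.

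Take $Q$ from Lemma \ref{div}. The forms $\sum_bQ_{ab}*dy^b$ are closed, so we may put
\[\Omega_a=\omega_a-d(\mu_{a\alpha}A^\alpha)+\sum_bQ_{ab}*dy^b,\qquad G=H-Q.\qedhere\]
\end{proof}

We now define the target. Let $\vartheta:[0,\infty)\to[0,\infty)$ be smooth, with $\vartheta=0$ on $[0,1]$, $\vartheta'>0$ on $(1,\infty)$ and $\vartheta(2)=1$. Put
\[\hat X=\{(q,\tau)\in X\times\R:\ \vartheta(\rho(q))+\tau^2=1\},\qquad N=\hat X\times\T^3 .\]
The smooth closed hypersurface $\hat X$ is the double of the disc bundle $\{\rho\leq2\}$. This bundle has even Euler number, so $\hat X$ is diffeomorphic to $S^2\times S^2$. Let $h_0$ be the metric induced on $N$ by the product metric of $X\times\R\times\T^3$. It does not depend on $K$.

The maps $v_j$ and $v$ take values in $\{\rho\leq1\}$, so
\begin{equation}\label{defu}
u_j(x)=(v_j(x),1,x),\qquad u(x)=(v(x),1,x)
\end{equation}
take values in $N$. Choose a smooth function $\psi\geq0$ on $N$ whose zero set is the closure of $u(\T^3\setminus\Sigma)$. Since $v$ is continuous off $\Sigma$,
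\begin{equation}\label{zero}
\psi(q,\tau,y)=0\ \text{ and }\ y\notin\Sigma\quad\Longrightarrow\quad(q,\tau,y)=u(y).
\end{equation}
With $\Gamma=G^+-(\tr G)\Id$, define
\begin{equation}\label{metric}
h=|\theta|^2+d\tau^2+\big(1+2|G^-|^2+2\psi\big)|dy|^2+\sum_{a,b}\Gamma_{ab}\,dy^ady^b .
\end{equation}
Taking $\delta$ small, and then multiplying $\psi$ by a small positive constant, we make $h$ a smooth Riemannian metric in any given $C^\infty$-neighborhood of $h_0$.

Let $w=(q,\tau,y)$ be a smooth map from an open subset of $\T^3$ into $N$. Put
\[P=(\partial_iy^b)_{b,i},\qquad Z=P-\Id,\qquad\cF_A(w)=\sum_iI_i\,\theta(\partial_iw),\]
and define a function $\ell(w)$ by
\begin{equation}\label{null}
\ell(w)\,dx=\Big(\frac32+\tr Z\Big)dx+\sum_adx^a\wedge w^*\Omega_a ,
\end{equation}
where $dx=dx^1\wedge dx^2\wedge dx^3$. Since the $\Omega_a$ are closed, $\ell$ is a null Lagrangian. The next lemma shows that it calibrates $u$.

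\begin{lem}\label{calib}
If $\delta$ is small enough, then every such map $w$ satisfies
\begin{equation}\label{ineq}
e(w)-\ell(w)\geq\frac18|Z|^2+\psi(w)|P|^2 .
\end{equation}
If $\tau\equiv1$ and $y(x)\equiv x$, then
\begin{equation}\label{eq}
e(w)-\ell(w)=\frac12|\cF_A(w)|^2+3\big(|G^-|^2+\psi\big)(w).
\end{equation}
In particular $e(u)=\ell(u)$ on $\T^3\setminus\Sigma$, and
\begin{equation}\label{recovery}
\lim_{j\to\infty}\int_{\T^3}\big(e(u_j)-\ell(u_j)\big)\,dx=0 .
\end{equation}
\end{lem}
\begin{proof}
Apply \eqref{alg} to $\xi_i=\theta(\partial_iw)$. Using \eqref{split} and $dx^a\wedge y^*(*dy^b)=(\cof P)_{ba}\,dx$, we find
\[\frac12\sum_i|\theta(\partial_iw)|^2\,dx=\Big(\frac12|\cF_A(w)|^2+\tr(G\cof P)\Big)dx+\sum_adx^a\wedge w^*\Omega_a .\]
We have $\cof(\Id+Z)=(1+\tr Z)\Id-Z^T+\cof Z$ and $\tr\Gamma=-2\tr G$. Hence
\begin{align*}
\tr(G\cof P)&=\tr G+\tr G\,\tr Z-G:Z+\tr(G\cof Z),\\
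\tfrac12\tr(P^T\Gamma P)&=-\tr G-\tr G\,\tr Z+G^+:Z+\tfrac12\tr(Z^T\Gamma Z),\\
\tfrac12|P|^2&=\tfrac32+\tr Z+\tfrac12|Z|^2 .
\end{align*}
Adding these and using \eqref{metric}, we obtain the energy identity
\begin{align}
e(w)-\ell(w)={}&\tfrac12|\cF_A(w)|^2+\tfrac12|\nabla\tau|^2+\tfrac12|Z|^2+\big(|G^-|^2+\psi\big)|P|^2\label{identity}\\
&-G^-:Z+\tr(G\cof Z)+\tfrac12\tr(Z^T\Gamma Z).\nonumber
\end{align}
This contains \eqref{eq}.

The last two terms of \eqref{identity} are bounded in absolute value by $C|G||Z|^2$. Choose $\delta$ so small that this is at most $\frac18|Z|^2$, and that $|G^-|\leq\frac18$. If $|P|\geq1$, then $|G^-:Z|\leq|G^-|^2|P|^2+\frac14|Z|^2$. If $|P|<1$, then $|Z|\geq\sqrt3-1>\frac12$, so $|G^-:Z|\leq\frac14|Z|^2$. In both cases \eqref{ineq} follows.

Off $\Sigma$ the map $v$ solves \eqref{Fueter}, so $\cF_A(u)=0$. Also $G^-$ and $\psi$ vanish along $u$. Thus $e(u)=\ell(u)$ there. Finally,
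\[\cF_A(u_j)=\sum_{i,\alpha}(A-A_j)^\alpha_i\,I_iV_\alpha(v_j)\to0\]
uniformly, and $(|G^-|^2+\psi)(u_j)\to0$ boundedly and almost everywhere. So \eqref{recovery} follows from \eqref{eq}.
\end{proof}

\section{Minimizing the Dirichlet energy in homotopy classes}

Write the points of $\T^n$ as $(x,x')\in\T^3\times\T^{n-3}$. We regard the maps \eqref{defu} as maps on $\T^n$ that do not depend on $x'$. By Theorem \ref{T1}, all the $u_j$ lie in one homotopy class, which we call $[u_0]$.

For a smooth map $w=(q,\tau,y)$ on $\T^n$, define $P$, $Z$ and $\ell(w)$ on each slice $\T^3\times\{x'\}$. Then \eqref{ineq} gives
\begin{equation}\label{ineqn}
e(w)-\ell(w)\geq\frac18|Z|^2+\psi(w)|P|^2+\frac12|\nabla_{x'}w|^2 .
\end{equation}

\begin{lem}\label{inf}
For every $w\in[u_0]$ we have $\int_{\T^n}\ell(w)=\inf_{[u_0]}E$. Moreover, $\{u_j\}$ is a minimizing sequence.
\end{lem}
\begin{proof}
The component $y$ is homotopic to the projection $\T^n\to\T^3$. Hence $y=x+g$ for a smooth $g:\T^n\to\R^3$, and $\tr Z=\operatorname{div}_xg$ has integral zero. On each slice, the integral of $dx^a\wedge w^*\Omega_a$ is a homotopy invariant, because $\Omega_a$ is closed. So $\int\ell(w)$ has the same value $\Lambda$ for all $w\in[u_0]$. By \eqref{ineqn} we have $E(w)\geq\Lambda$, and by \eqref{recovery} we have $E(u_j)\to\Lambda$.
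\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Statement (i) follows from Theorem \ref{T1}(ii).

Off $\sing u$ we have $e(u)=\ell(u)$. A smooth variation with compact support in this open set does not change the integral of $\ell$, so by \eqref{ineqn} it cannot lower the energy. Hence $u$ is harmonic there. The singular set lies in a subtorus of codimension two, which has zero capacity. Since $u\in W^{1,2}$, the usual logarithmic cut-off shows that $u$ is weakly harmonic on $\T^n$.

To prove (ii), let $w_k=(q_k,\tau_k,x+g_k)$ be a minimizing sequence in $[u_0]$. By Lemma \ref{inf} and \eqref{ineqn},
\begin{equation}\label{tozero}
\int_{\T^n}|\nabla g_k|^2\to0,\qquad\int_{\T^n}\psi(w_k)|P_k|^2\to0 .
\end{equation}
Let $\bar g_k$ be the mean value of $g_k$, put $c_k=(-\bar g_k,0)$, and replace $w_k$ by $w_k(\cdot+c_k)$. The new $g_k$ has mean zero, so $g_k\to0$ in $W^{1,2}$ by the Poincar\'e inequality.

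Let $w$ be the weak limit of a subsequence. Passing to a further subsequence, we have $w_k\to w$ and $P_k\to\Id$ almost everywhere. The last component of $w$ is $x$. By \eqref{tozero} and Fatou's lemma, $\psi(w)=0$ almost everywhere. Hence $w=u$ by \eqref{zero}. Since $\{w_k\}$ is bounded in $W^{1,2}$, the whole sequence converges weakly to $u$.

To prove (iii), observe from \eqref{metric} that $e(u_j)-\frac12|\nabla v_j|^2$ is an affine function of $\nabla v_j$, whose coefficients are smooth functions of $(v_j,x)$. These coefficients converge strongly in $L^2$, and $\nabla v_j$ converges weakly. So Lemma \ref{inf} and Theorem \ref{T1}(iii) give
\[\inf_{[u_0]}E=\lim_{j\to\infty}E(u_j)=E(u)+a_0(2\pi)^{n-3}\cH^1(K)=E(u)+a_0\cH^{n-2}(\sing u).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
If $\cH^1(K)=0$, then $E(w_k)\to E(u)$ by Theorem \ref{T2}(iii), so the weak convergence in (ii) is strong. Thus $u$ belongs to the strong closure of $[u_0]$ and minimizes $E$ there.

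This closure is preserved by composition with diffeomorphisms of $\T^n$ isotopic to the identity. It is also preserved by $w\mapsto\pi_N(w+t\phi)$, where $\pi_N$ is the nearest point projection onto $N$, $\phi$ is smooth and $t$ is small. Hence $u$ is stationary and stable.

Finally, for each $d\in[0,1]$ there is a Cantor set $K$ of measure zero and Hausdorff dimension $d$. For this set, $\sing u$ has dimension $n-3+d$.
\end{proof}

\section{Minimizing the Dirichlet energy with prescribed boundary values}

\begin{proof}[Proof of Theorem \ref{T3}]
Regard $K$ as a subset of $\T$ and $\overline{B^3}$ as a subset of $\T^3$, and take $h$ and $u$ from Section 3. Since $\Sigma$ is a compact subset of $B^3$, the map $\varphi=u|_{\partial B^3}$ is smooth.

Let $w=(q,\tau,y)$ be a smooth extension of $\varphi$. The ball is simply connected and its boundary is connected, so $y=x+g$ with $g:\overline{B^3}\to\R^3$ vanishing on $\partial B^3$. By Stokes' theorem,
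\[\int_{B^3}\ell(w)\,dx=\frac32|B^3|+\sum_a\int_{\partial B^3}x^a\,\varphi^*\Omega_a=:\Lambda .\]
This number does not depend on $w$, and $E(w)\geq\Lambda$ by \eqref{ineq}.

Choose $\beta\in C_c^\infty(B^3,[0,1])$ with $\beta=1$ near $\Sigma$. For large $j$ the maps
\[\tilde u_j=\big(\pi(\beta v_j+(1-\beta)v),\,1,\,x\big)\]
are smooth extensions of $\varphi$. They agree with $u_j$ on a fixed neighborhood of $\Sigma$, and converge smoothly to $u$ outside it. By Lemma \ref{calib}, $E(\tilde u_j)\to\Lambda$. So $\Lambda$ is the infimum of $E$ among smooth extensions.

Consequently, every minimizing sequence satisfies \eqref{tozero} on $B^3$. As $g_k$ vanishes on $\partial B^3$, we get $g_k\to0$ in $W^{1,2}$. As in Section 4, Fatou's lemma and \eqref{zero} show that the sequence converges weakly to $u$. By Theorem \ref{T1}(ii), $\sing u=\{0\}\times K$.
\end{proof}

\begin{thebibliography}{99}

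\bibitem{BT} C. Bellettini and G. Tian, \emph{Compactness results for triholomorphic maps}, J. Eur. Math. Soc. 21 (2019).

\bibitem{B} F. Bethuel, \emph{On the singular set of stationary harmonic maps}, Manuscripta Math. 78 (1993), 417--443.

\bibitem{BBC} F. Bethuel, H. Brezis and J.-M. Coron, \emph{Relaxed energies for harmonic maps}, in: Variational Methods (Paris, 1988), Birkh\"auser, 1990.

\bibitem{C} E. Calabi, \emph{M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 269--294.

\bibitem{CL} J. Chen and J. Li, \emph{Quaternionic maps between hyperk\"ahler manifolds}, J. Differential Geom. 55 (2000).

\bibitem{DWW} Z. Dai, H. Wang and W. Wang, \emph{Finiteness of singularities for higher-weight axially symmetric minimizers of the relaxed Dirichlet energy}, arXiv:2611.07414.

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

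\bibitem{EH} T. Eguchi and A. J. Hanson, \emph{Self-dual solutions to Euclidean gravity}, Ann. Physics 120 (1979), 82--106.

\bibitem{E} L. C. Evans, \emph{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. 116 (1991), 101--113.

\bibitem{GMS} M. Giaquinta, G. Modica and J. Sou\v cek, \emph{The Dirichlet energy of mappings with values into the sphere}, Manuscripta Math. 65 (1989), 489--507.

\bibitem{HLP} R. Hardt, F.-H. Lin and C.-C. Poon, \emph{Axially symmetric harmonic maps minimizing a relaxed energy}, Comm. Pure Appl. Math. 45 (1992), 417--459.

\bibitem{HNS} S. Hohloch, G. Noetzel and D. Salamon, \emph{Hypercontact structures and Floer homology}, Geom. Topol. 13 (2009).

\bibitem{H} M.-C. Hong, \emph{The rectified $n$-harmonic map flow with applications to homotopy classes}, arXiv:1503.02721.

\bibitem{JLY} W. Jiang, C. Li and W. Yu, \emph{Prescribed singular sets for stationary harmonic maps}, arXiv:2609.21443.

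\bibitem{L} F.-H. Lin, \emph{Mapping problems, fundamental groups and defect measures}, Acta Math. Sin. (Engl. Ser.) 15 (1999), 25--52.

\bibitem{Li} Z. Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.

\bibitem{SaU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981), 1--24.

\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982), 307--335.

\bibitem{S} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023); arXiv:2101.06401.

\bibitem{Wa} T. Walpuski, \emph{A compactness theorem for Fueter sections}, Comment. Math. Helv. 92 (2017).

\bibitem{W1} B. White, \emph{Infima of energy functionals in homotopy classes of mappings}, J. Differential Geom. 23 (1986), 127--142.

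\bibitem{W2} B. White, \emph{Homotopy classes in Sobolev spaces and the existence of energy minimizing maps}, Acta Math. 160 (1988), 1--17.

\end{thebibliography}

\end{document}
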